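\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Global negative energy solutions of the Zakharov system]
{Global solutions with negative Hamiltonian of the Zakharov system in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q55, 35B44}
\keywords{Zakharov system, negative Hamiltonian, infinite time blow-up, blow-up rate}

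\begin{document}

\begin{abstract}
We consider the scalar Zakharov system in $\R^2$. Radial solutions with negative Hamiltonian blow up in finite time, and the same has been expected without symmetry. We show that this is false. For every sufficiently negative $H$ we construct a solution in the energy space, with Hamiltonian $H$ and finite variance, which exists for all $t\ge0$. It blows up in infinite time at the rate
$$\log\|\nabla\psi(t)\|_{L^2}\sim C|H|^{1/3}t^{2/3}.$$
The solution consists of an excited state and of much smaller ground states placed on one of its nodal circles.
\end{abstract}

\maketitle

\section{Introduction}

The interaction of Langmuir oscillations with ion sound in a plasma is modelled by the Zakharov system \cite{Z}. We study its scalar version in the plane,
\begin{align}
&i\partial_t\psi+\Delta\psi=n\psi,\label{z1}\\
&\partial_tn+\dv v=0,\qquad \partial_tv+\nabla(n+|\psi|^2)=0,\label{z2}
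\end{align}
where $\psi$ is complex, $n$ is real and $v$ is a gradient field. The mass $\int|\psi|^2$ and the Hamiltonian
$$H=\int|\nabla\psi|^2+n|\psi|^2+\tfrac12n^2+\tfrac12|v|^2$$
are conserved. The system is locally wellposed in the energy space $H^1\times L^2\times L^2$ \cite{BC,GTV}. The local solution is unique in a Bourgain space, its lifespan and its norm in that space are controlled by the norm of the data, it depends continuously on the data, and it is smooth if the data are.

A basic question is which solutions collapse. For the cubic Schr\"odinger equation, negative energy and finite variance force blow-up in finite time \cite{Gl}. For the Zakharov system in dimensions two and three, Merle \cite{Mv} proved that a radial solution with $H<0$ blows up in finite or infinite time, and asked whether the second case can occur. Liu \cite{Liu} recently showed that, for radial solutions, it cannot. Numerical simulations have supported the belief that finite time blow-up holds for all data with $H<0$, without symmetry; see \cite[Remark 2.2]{CCS2}.

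More is known about individual singularities. In two dimensions, self-similar blow-up solutions were constructed by Glangetas and Merle \cite{GM}. Their rate is the slowest possible \cite{Mr}, and those close to the ground state are stable under nonradial perturbations \cite{GLM}. In three dimensions, a lower bound for the rate was obtained in \cite{CCS1}, and asymptotically self-similar solutions were constructed in \cite{Yin}.

We prove here that, in two dimensions, a negative Hamiltonian does not imply finite time blow-up. Let $Q$ be the positive radial solution in $H^1(\R^2)$ of
\begin{equation}\label{bs}
\Delta R-R+R^3=0 .
\end{equation}

\begin{theorem}\label{main}
There exist a sign-changing radial solution $R$ of \eqref{bs}, a regular polygon $x_1,\dots,x_k$ inscribed in a nodal circle of $R$, and constants $c,H_0>0$ with the following property. For every $H\le-H_0$, the system \eqref{z1}-\eqref{z2} has a global solution
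$$(\psi,n,v)\in C([0,\infty);H^1\times L^2\times L^2)$$
with Hamiltonian $H$ and $\sup_{t\ge0}\norm{x\psi(t)}_{L^2}<\infty$. As $t\to\infty$,
\begin{align*}
\psi&=e^{i\theta_1}\sum_{j}\frac1LQ\Big(\frac{x-Dx_j}{L}\Big)+\frac{e^{i\theta_2}}DR\Big(\frac xD\Big)+o_{L^2}(1),\\
n&=-\sum_{j}\frac1{L^2}Q^2\Big(\frac{x-Dx_j}{L}\Big)-\frac1{D^2}R^2\Big(\frac xD\Big)+O_{L^2}(t),
\end{align*}
where $\theta_1(t),\theta_2(t)$ are real and
$$\log\frac1{D(t)}\sim2c|H|^{1/3}t^{2/3},\qquad\log\frac1{L(t)}\sim3c|H|^{1/3}t^{2/3}.$$
Both $\norm{\nabla\psi}_{L^2}$ and $\norm n_{L^2}$ are comparable to $1/L$.
\end{theorem}

\begin{remark}
Thus the radial assumption in \cite{Liu} cannot be removed in dimension two, and the infinite time alternative of \cite{Mv} does occur. Our solutions have large mass and are finely tuned. We do not claim that they are more regular than stated, and we say nothing about dimension three.
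\end{remark}

\begin{remark}
The mechanism is the following. A bubble of size $L$ has an inertia of order $L^{-2}$, so the small bubbles brake the collapse of the large one, to whose nodal circle they are pinned. The motion is governed by an energy of the form
$$\frac I2\frac{\dot D^2}{L^2}-\kappa\frac{L^2}{D^4}+K_1\frac{L^4}{D^6}\log\frac DL+\cdots .$$
When the forces acting on $L$ balance, the sum of the first two terms equals $-2$ times the third. Hence $H$ has the sign of $-K_1$. We find that $K_1>0$ exactly when the radius of the nodal circle exceeds $\sqrt2$.
\end{remark}

The proof uses several known techniques. The solution is a limit of solutions integrated backward in time, as in \cite{M90} and in the construction of strongly interacting bubbles in \cite{MR}. The energy is combined with virial functionals as in \cite{RS}, and unstable modes are removed by the topological argument of \cite{CMM}. We expand $\psi$ on eigenfunctions of $-\Delta+n(t)$ and integrate by parts in time, as in the adiabatic theorem \cite{K}. This separation of the two time scales is also used for the Zakharov system in \cite{KS,GLM}.

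The paper is arranged as follows. Section 2 contains spectral facts about bound states. In Section 3 we expand the potential energy of the configuration. Section 4 is devoted to the adiabatic and virial estimates, and the solution is constructed in Section 5.

\section{Preliminary results}

We write $\norm\cdot$ for the $L^2$ norm, $(f,g)=\int fg$ without conjugation, and $\Lambda=1+x\cdot\nabla$.

Equation \eqref{bs} has exponentially decaying radial solutions with any prescribed number of zeros \cite{MTW}. Let $R$ be one of them, with $R(0)>0$. It satisfies $\int R^4=2\int R^2$. Put $f=R^3-R$ and $F=R^4/4-R^2/2$. The quantity $R'^2+2F$ decreases to $0$, so
\begin{equation}\label{pos}
R'^2+2F>0,\qquad\text{that is,}\qquad\Delta\log|R|<-R^2/2 .
\end{equation}
In particular each nodal interval contains exactly one critical point, and $|R|>\sqrt2$ there.

\begin{lemma}\label{lR}
(i) The operator $L_+=-\Delta+1-3R^2$ has no radial kernel.

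(ii) On radial functions, $-1$ is the largest negative eigenvalue of $h_0=-\Delta-R^2$, and $h_0u=0$ has no bounded solution $u\ne0$.

(iii) If $R$ has sufficiently many zeros, one of them exceeds $\sqrt2$.
\end{lemma}

The proof of (i) is a linearized form of the comparison method used for uniqueness in \cite{CGY}. The proof of (ii) is Lichnerowicz's eigenvalue bound for the metric $R^2|dx|^2$.

\begin{proof}
(i) Suppose that $\varphi$ is in the radial kernel, with $\varphi(0)=1$. It decays exponentially. Set
$$M=r(R'\varphi-R\varphi'),\qquad N=r^2(R'\varphi'+f\varphi),\qquad\xi=\varphi/(rR'),$$
$N_1=N+2r\varphi'F/f$ and $N_2=N-2r^2F\xi$. Then $M'=2rR^3\varphi$, $N'=2rf\varphi$, $\xi'=N/(r^3R'^2)$, and
$$N_1'=\frac{R^2(R^4-R^2+2)}{2rf^2}N,\qquad N_2'=-\frac{2F}{rR'^2}N_2-4rF\Big(1+\frac F{R'^2}\Big)\xi .$$
Where $|R|\le\sqrt2$ we have $F\le0$. These equations and \eqref{pos} give:

$(*)$ if $N_2>0$ and $\xi\ge0$ at some point, then $N_2$ is nondecreasing and $\xi>0$ afterwards, as long as $|R|\le\sqrt2$.

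Let $[r_1,r_2]$ be a component of $\{|R|\ge\sqrt2\}$. Changing the signs of $R$ and $\varphi$ if necessary, we take $R>0$ there. Assume that either $r_1=0$, or $N(r_1)>0$ and $\xi>0$ from the previous zero of $R$ up to $r_1$.

We claim that $N>0$ on $(r_1,r_2]$. At a first zero $r_*$ we would have $N_1>0$, hence $\varphi'>0$, and $N'\le0$, hence $\varphi\le0$. Then $N=0$ gives $R'(r_*)\ge0$, which is impossible if $r_1=0$. Otherwise $\xi$ increases on $(r_1,r_*)$, so $\varphi>0$ there. This contradicts $\varphi(r_*)\le0<\varphi'(r_*)$.

It follows that $\varphi>0$ up to and including the critical point, and that $\xi$ increases after it. If $\xi(r_2)\ge0$, we apply $(*)$ from $r_2$. If not, $\varphi>0$ up to $r_2$. Now $M\ge0$ at the left end of the nodal interval, $M$ increases while $\varphi>0$, and $M\le0$ at the right end if $\varphi$ stays positive. So $\varphi$ has a first zero inside the nodal interval. There $\xi=0$ and $N_2=r^2R'\varphi'>0$, and $(*)$ applies again.

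In both cases our assumption is reproduced for the next component. After the last one, $N_2$ is eventually positive and nondecreasing, although it tends to $0$. This is a contradiction.

(ii) On a nodal domain, let $\mu$ be the minimum of $\int|\nabla u|^2/\int R^2u^2$ over radial $u$ with $\int R^2u=0$. For a minimizer, put $p=ru'$, $\Omega=r|R|$, $y=\log r$ and $\beta=\Omega_y/\Omega$. Then $(\Omega^{-2}p_y)_y=-\mu p$. The function $p$ vanishes to third order at a zero of $R$, to second order at the origin, and like $rR^2$ at infinity. Integrating by parts and using $\beta_y<-\Omega^2/2$, which is \eqref{pos}, we get
$$0\le\int\Omega^{-2}(p_y-2\beta p)^2dy=\int(\mu+2\beta_y\Omega^{-2})p^2dy<(\mu-1)\int p^2dy .$$
Thus $\mu>1$. If $R$ has $j$ zeros, the form $\int|\nabla u|^2-R^2u^2$ is therefore positive definite on a radial subspace of codimension $j+1$. By Sturm's theorem $R$ is the $(j+1)$-th eigenfunction. A further negative eigenvalue, or a bounded solution of $h_0u=0$, would give a space of dimension $j+2$ on which the form is nonpositive.

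(iii) Let $\mathsf e=R'^2+2F$, so that $(r^2\mathsf e)'=4rF\ge-r$. Across a nodal interval, $r^2\mathsf e$ increases by $\int r(R'^2-R^2)dr$. For an interval contained in $[0,\sqrt2]$ this is bounded below by a positive constant, by the Poincar\'e and Sobolev inequalities and the identity $\int r(R'^2+R^2)=\int rR^4$. If all $j$ zeros lie in $[0,\sqrt2]$ and $j$ is large, then $\mathsf e\ge cj$ on $[2,3]$. The part of $[2,3]$ where $4F\le cj$ has length $O(j^{-1/4})$, because $|R'|\gtrsim j^{1/2}$ there. So has the remaining part, by Sturm comparison, since $R^2\gtrsim j^{1/2}$ there and $R$ does not vanish. This is absurd.
\end{proof}

Let $\mathcal N$ be convolution with $-\frac1{2\pi}\log|Y|$. Let $\cC_0=2QL_-^{-1}Q$, where $L_-=-\Delta+1-Q^2$ and $L_-^{-1}Q=0$.

\begin{lemma}\label{lQ}
(i) There are solutions of $\Delta Z+Q^2Z=0$ of the following forms: a radial $Z_0=\mathcal N(Q^2Z_0)+\mathrm{const}$ with $\int Q^2Z_0=1$; and, for each homogeneous harmonic polynomial $P$ of positive degree, a solution $Z=P+\mathcal N(Q^2Z)$ with the angular dependence of $P$. The solution $Z_1$ for $P=Y_1$ satisfies $B:=\int Q^2Z_1Y_1>0$.

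(ii) If $(u,Q)=0$, then $\int|\nabla u|^2-Q^2|u|^2\gtrsim\int|\nabla u|^2+Q^2|u|^2$.

(iii) $1-\cC_0\ge0$, and its kernel is spanned by $\partial_1Q^2$, $\partial_2Q^2$ and $Q\Lambda Q$.
\end{lemma}

\begin{proof}
The existence of $Z_0$ follows from Lemma \ref{lR}(ii). Let $p=r^{-1}\int_0^rQ^2s\,ds$. Integrating \eqref{pos} gives $-2Q'/Q>p$. Therefore
$$-p''-p'/r+p/r^2=-(Q^2)'>Q^2p .$$
This positive strict supersolution shows that the form $\int|\nabla u|^2-Q^2u^2$ is positive definite on every angular mode $m\ge1$. Hence the regular zero energy solution in such a mode is positive and grows like $r^m$. This proves (i).

For the norm on the right side of (ii), the form is a compact perturbation of the identity. We have just seen that it is nondegenerate, with one negative direction. The condition $(u,Q)=0$ is orthogonality, for this form, to the negative vector $Q$. This proves (ii).

Finally,
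$$(\eta,(1-\cC_0)\eta)=\min_{u\perp Q}\ \norm{\eta+2Qu}^2+2(u,(-\Delta+1-3Q^2)u).$$
The last form is nonnegative on $Q^\perp$, with null space spanned by $\partial_1Q$, $\partial_2Q$ and $\Lambda Q$ \cite{W,Kw}. This proves (iii).
\end{proof}

\section{Static estimates}

Fix $R$ with a zero $r_0>\sqrt2$, and an integer $k\ge3$ with $k^2>3\sup r^2R^2$. Let $x_j=r_0e^{2\pi ij/k}$, and let $\rho(x)$ be the distance to $\{x_1,\dots,x_k\}$. From now on, \emph{all functions are invariant under the symmetry group of this polygon}, and operators are restricted to such functions. On the nonradial ones, $h_0\ge0$ and $L_+\ge1$. So Lemma \ref{lR} describes the negative spectrum of $h_0$, and $L_+$ is invertible.

For small $\e>0$ put
$$\ell=\log\frac1\e,\quad V=\sum_j\e^{-2}Q^2\Big(\frac{x-x_j}\e\Big),\quad M_1=k\norm Q^2,\quad M_2=\norm R^2 .$$
Let $\cC$ be the sum of the $k$ copies of $\cC_0$ centred at the $x_j$ at scale $\e$. In this section
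$$n=-R^2-V+\nu,\qquad\norm\nu\le\ell^3\e^2,\qquad h=-\Delta+n .$$

We write $A\preceq B$, or $A=\tO(B)$, if $|A|\le C_\theta\e^{-\theta}B$ for every $\theta>0$. Constants in $\lesssim$ depend only on $R$ and $k$. Errors $O(\e^\infty)$ caused by exponential tails are omitted. Let $\norm u_*$ be the norm of multiplication by $u$ on $H^1$, or equivalently on $H^{-1}$. For $0<\theta<1$,
\begin{equation}\label{mult}
\norm u_{L^\infty}\lesssim\norm u_*\le C_\theta\norm u_{H^1}^{1-\theta}\norm u_{H^2}^\theta .
\end{equation}

\begin{lemma}\label{lspec}
(i) The lowest eigenvalue $\lambda_1\sim-\e^{-2}$ of $h$ is simple. Its normalized eigenfunction $\phi_1$ decays like $\e^{-1}e^{-\rho/2\e}$, and
\begin{gather}
M_1\lambda_1+\tfrac12\norm n^2=\tfrac12\norm{\nu-R^2}^2-\tfrac12(\nu,\cC\nu)+\tO(\e^5),\label{l1}\\
M_1\phi_1^2=V-\cC\nu+\tO_{L^2}(\e^3).\notag
\end{gather}

(ii) If $u\perp\phi_1$, then
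$$\int(V+\phi_1^2)|u|^2\lesssim\norm u_{H^1}^2\lesssim(hu,\bar u)+C\norm u^2 .$$

(iii) The rest of the spectrum below $-1/2$ consists of simple eigenvalues $\mu$, in bijection with the negative eigenvalues $\mu^0$ of $h_0$. The normalized eigenfunctions decay exponentially, uniformly in $\e$, and
$$|\mu-\mu^0|+\norm{\phi-\phi^0}_{H^1}^2+\int V\phi^2\lesssim1/\ell .$$
The reduced resolvent $G$ of $h$ at such an eigenvalue satisfies
\begin{equation}\label{res}
\norm{Gu}_{H^1}\lesssim\norm u_{H^{-1}},\qquad\norm{Gu}_*+\e\norm{Gu}_{H^2}\preceq\norm u ,
\end{equation}
and $\norm\phi_*+\e\norm\phi_{H^2}\preceq1$.
\end{lemma}

\begin{proof}
(i) Dilate so that the small bubbles have size one. The potential $\nu-R^2$ becomes $\tO(\e^2)$ in $L^2+L^\infty$. Since $R(r_0)=0$, it is also $\tO(\e^3)$ in $L^2$ with the weight $\langle\rho\rangle^{-4}$. By Lemma \ref{lQ}(ii), $-\Delta-Q^2$ has only one negative eigenvalue. The statement is then second order perturbation theory, together with $\int Q^4=2\int Q^2$ and $\norm{\cC R^2}\lesssim\e^3$.

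(ii) Use a partition of unity at scale one and Lemma \ref{lQ}(ii) near each $x_j$. By (i), the orthogonality condition there holds up to a negligible error.

(iii) Let $\chi_\e$ be a logarithmic cut-off, equal to $0$ for $\rho\le\e^{3/4}$ and to $1$ for $\rho\ge\e^{1/2}$, so that $\norm{1-\chi_\e}_{H^1}^2\lesssim1/\ell$. Then $\chi_\e\phi^0$ is a quasimode orthogonal to $\phi_1$. Its residual is $O(\ell^{-1/2})$ in $H^{-1}$, and its Rayleigh quotient is $\mu^0+O(1/\ell)$.

Conversely, by (ii), normalized eigenfunctions other than $\phi_1$ with eigenvalue below $-1/2$ are bounded in $H^1$. They decay uniformly by Agmon's estimate. Their limits as $\e\to0$ solve the equation for $h_0$ away from the $x_j$, hence everywhere. So there are no further eigenvalues.

The estimates on $\mu$ and $\phi$, and the first bound in \eqref{res}, now follow from (ii) and the spectral theorem. The remaining bounds follow from $\norm u_{H^2}\lesssim\norm{hu}+\norm u+\e^{-1}\norm u_{L^\infty}$ and \eqref{mult}.
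\end{proof}

Let $(\lambda_2,\phi_2)$ be the eigenpair close to $(-1,R/\sqrt{M_2})$. The eigenvalues strictly between $\lambda_1$ and $\lambda_2$ will be called \emph{intermediate}.

Let $\cG$ be the reduced resolvent of $h_0$ at $-1$, let $\Pi$ be the projection on $R$, and let $\cG_0=(1-\Delta)^{-1}$. The resolvent identity gives
\begin{equation}\label{rid}
\cG=\cG_0+\cG_0R(1+R\cG R)R\cG_0-\cG_0\Pi-\Pi\cG_0 .
\end{equation}
Put $\cH=1-2R\cG R$, and define $\gamma_0,\gamma_1$ by
$$(\gamma_0,u)=\cG(Ru)(x_j),\qquad(\gamma_1,u)=\partial_r\cG(Ru)(x_j).$$
Call a real function $u$ \emph{admissible} if it is bounded, decays exponentially, has integral zero, and satisfies $|u(x_j+x)-u(x_j-x)|\le C|x|^{1/2}$. Since $R(x_j)=0$, \eqref{rid} shows that $\gamma_0$ and $\gamma_1$ are admissible.

Since $L_+$ is invertible and $L_+\Lambda R=-2R$, the kernel of $\cH$ is spanned by $e_0=2R\Lambda R$, and $\cG(Re_0)=\Lambda R$. With $R_1=R'(r_0)$ this gives
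\begin{equation}\label{e0}
(\gamma_0,e_0)=r_0R_1,\qquad(\gamma_1,e_0)=R_1 .
\end{equation}

\begin{lemma}\label{lexp}
There are $\kappa>0$, $K=K_1\ell+K_0$ with $K_1>0$, $T=\frac\ell{2\pi}+\mathrm{const}$, and $\nu_\ell=\nu^{(0)}+\ell\nu^{(1)}$ with $\nu^{(0)},\nu^{(1)}$ admissible, such that the following holds. Put
$$\eta=\e^{-2}\nu-\nu_\ell,\qquad\cH_\ell=\cH+\frac{2k}T\gamma_0\otimes\gamma_0 .$$
Then
\begin{gather}
M_2\lambda_2+\tfrac12\norm{\nu-R^2}^2=-\kappa\e^2+\e^4\big(K+\tfrac12(\eta,\cH_\ell\eta)\big)+\tO(\e^5),\label{l2}\\
M_2\phi_2^2=R^2-\nu+\e^2\cH_\ell\eta+\tO_{L^2}(\e^3),\label{p2}
\end{gather}
and $\e\partial_\e$ may be applied to \eqref{l2} at fixed $\nu$. Moreover $\sqrt{M_2}\phi_2=\phi_*+\phi_{**}$, where
\begin{equation}\label{p3}
\begin{gathered}
|\nabla\phi_*|\lesssim1,\qquad|\phi_*-R|\lesssim\e,\qquad\norm{\phi_*-R}\preceq\e^2,\qquad\norm{\phi_*-R}_{H^1}\lesssim\e,\\
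\norm{\phi_{**}}_{H^1}+\e\norm{\phi_{**}}_{H^2}\preceq\e^2 .
\end{gathered}
\end{equation}
Near $x_j$, in coordinates $Y=(x-x_j)/\e$ with $Y_1$ in the radial direction, $\phi_*=\e R_1Z_1(Y)+O(\e^2\langle Y\rangle^2)$, and this may be differentiated in $Y$.
\end{lemma}

\begin{proof}
Near $x_j$ we have $R=\e R_1Y_1+\e^2P(Y)+O(\e^3|Y|^3)$. The quadratic polynomial $P$ is harmonic, because $\Delta R(x_j)=0$. Let $Z_2$ be the corresponding solution in Lemma \ref{lQ}. For $\alpha=\tO(1)$ set, near each $x_j$,
$$Z=\e R_1Z_1+\e^2Z_2+\e^2\alpha Z_0,\qquad S=VZ=S_1+S_2+S_0 .$$
Let $u=\cG(S-\nu R)$ and $\Phi=R+u$. Then $\norm u\preceq\e^2$, $\norm u_{H^1}\preceq\e$, and
\begin{gather}
(h+1)\Phi=V(Z-\Phi)+\nu u-\Pi(S-\nu R),\label{qm}\\
(\Phi,(h+1)\Phi)=\mathcal F-\int V(\Phi-Z)^2+\int\nu u^2,\notag
\end{gather}
where
$$\mathcal F=\int\nu R^2-(S-\nu R,\cG(S-\nu R))-2(S,R)+\int VZ^2 .$$

The kernel of $\cG_0$ is
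$$-\tfrac1{2\pi}(1+\tfrac14|x|^2)\log|x|+c+c'|x|^2+O(|x|^4|\log|x||).$$
Put $\beta=R_1B$. At each $x_j$, the source $S_1$ has no mass and has dipole moment $\e^2\beta$, the source $S_0$ has mass $\e^2\alpha$ and no dipole moment, and $S_2$ has neither. Hence
\begin{equation}\label{src}
R\cG S=k\e^2(\beta\gamma_1+\alpha\gamma_0)+\tO_{L^2}(\e^3),
\end{equation}
and $R\cG_0S$ has an expansion of the same type. Near $x_j$, the functions $(\cG-\cG_0)S$ and $\cG(\nu R)$, and the fields of the other bubbles, are $\tO(\e^2)$ in $H^2$. By the equations for $Z_0,Z_1,Z_2$, it follows that $\Phi-Z$ is constant near $x_j$ up to $\tO(\e^3\langle Y\rangle^3)$.

We now expand $\mathcal F$, using \eqref{rid}. The terms of order $\e^2$ at one bubble are $\e^2R_1^2$ times
$$-\int Q^2Z_1(Z_1-Y_1)-2\int Q^2Z_1Y_1+\int Q^2Z_1^2=-B .$$
Those of order $\e^3$ vanish by parity. At order $\e^4$, the factor $\ell$ arises only from the part $\frac\ell{2\pi}(1+\frac14\e^2|Y-Y'|^2)$ of the kernel. Per bubble, it contributes $\frac\ell{2\pi}\e^4\alpha^2-\frac\ell{4\pi}\e^4\beta^2$ to $(S,\cG S)$. With $\kappa=kR_1^2B$ and $\hat\nu=\e^{-2}\nu$, we obtain for some constants $c_0,c_1$
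\begin{multline*}
\mathcal F=\int\nu R^2-(\nu R,\cG\nu R)-\kappa\e^2\\
+k\e^4\Big[\frac{\ell\beta^2}{4\pi}+c_0+2(\beta\gamma_1+\alpha\gamma_0,\hat\nu)-2c_1\alpha-T\alpha^2\Big]+\tO(\e^5).
\end{multline*}

Choose $\alpha$ to be the critical point of the quadratic polynomial $\mathcal F$. Then $\alpha=((\gamma_0,\hat\nu)-c_1)/T+\tO(\e)$. Since $\partial_\alpha\mathcal F=-2\e^2\int VZ_0(\Phi-Z)$, the constant in $\Phi-Z$ is $\tO(\e^3)$. By \eqref{qm}, $\Phi$ is a quasimode with residual $\tO(\e^3)$ in $H^{-1}$. By \eqref{res},
$$\sqrt{M_2}\phi_2=\Phi+\tO_{H^1}(\e^3),\qquad M_2(\lambda_2+1)=\mathcal F+\tO(\e^5).$$
So the left side of \eqref{l2} equals $-\kappa\e^2+\tO(\e^5)$ plus $\e^4$ times
$$\tfrac12(\hat\nu,\cH\hat\nu)+k\Big[\frac{\ell\beta^2}{4\pi}+c_0+2\beta(\gamma_1,\hat\nu)+\frac{((\gamma_0,\hat\nu)-c_1)^2}T\Big].$$

A critical point $\nu_\ell$ of this functional solves
$$\cH\nu_\ell=-2k(\beta\gamma_1+\alpha_*\gamma_0),\qquad(\gamma_0,\nu_\ell)=c_1+T\alpha_* .$$
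By \eqref{e0}, the first equation is solvable exactly when $\alpha_*=-\beta/r_0$. The second then fixes the component along $e_0$, which is affine in $\ell$. The first equation shows that $\nu_\ell$ is admissible. By \eqref{e0} again, the critical value is affine in $\ell$, with slope
$$K_1=\frac{k\beta^2}{4\pi}-\frac{k\alpha_*^2}{2\pi}=\frac{k\beta^2}{4\pi}\Big(1-\frac2{r_0^2}\Big)>0 .$$
This proves \eqref{l2}, and \eqref{p2} follows from \eqref{src}. The last assertions hold with $\phi_*=R+\cG_0S_1$; the $H^2$ bound comes from the equation for $\phi_{**}$ and \eqref{mult}.

Finally, each $(\e\partial_\e)^NV$ is $\tO(1)$ as a form on $H^1$. By \eqref{res}, all such derivatives of $\lambda_2$ are $\tO(1)$. Interpolating with $N$ large shows that the remainder in \eqref{l2} is still $\tO(\e^5)$ after one differentiation.
\end{proof}

With $\cA=\cH_\ell-\cC$, the two lemmas give
\begin{gather}
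M_1\lambda_1+M_2\lambda_2+\tfrac12\norm n^2=-\kappa\e^2+\e^4\big(K+\tfrac12(\eta,\cA\eta)\big)+\tO(\e^5),\label{U}\\
w_{\rm ad}:=n+M_1\phi_1^2+M_2\phi_2^2=\e^2\cA\eta+\tO_{L^2}(\e^3).\label{wad}
\end{gather}

The operator $\cH$ is the identity minus a compact operator. Its negative index equals that of $|\nabla|\cH|\nabla|$, whose essential spectrum is $[0,\infty)$. The negative eigenfunctions of the latter provide functions $e_i$, $i\ge1$, which span a maximal negative subspace of $\cH$ and satisfy
$$g_i:=\cH e_i,\qquad\Delta g_i=\vartheta_i^2e_i,\qquad\vartheta_i>0,\qquad(e_i,g_j)=-\delta_{ij}.$$
Since $(\Delta-\vartheta_i^2)g_i=2\vartheta_i^2R\cG Re_i$, the $g_i$ decay exponentially and belong to $H^4$, and the $e_i$ are admissible.

Let $z_1,z_2$ be the derivatives of $V$ with respect to $r_0$ and $\e$, normalized in $L^2$. Put
$$\tn\eta^2=\inf_{t,t_1,t_2}\ \norm{\eta-te_0-t_1z_1-t_2z_2}^2+t^2/\ell .$$

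\begin{lemma}\label{lcoer}
If $\norm\eta\preceq1$, then
\begin{gather*}
\tn\eta^2\lesssim(\eta,\cA\eta)+C\sum_i(\eta,g_i)^2+\tO(\e^{1/2}),\\
\norm{\cA\eta}+\ell^{-1/2}|(\gamma_0,\eta)|+\norm\eta_{L^2(\Omega)}\lesssim\tn\eta+\tO(\e^{1/2}),
\end{gather*}
for any set $\Omega$ on which $e_0,z_1,z_2$ have norm $O(\e^{1/2})$.
\end{lemma}

\begin{proof}
The second estimate follows from $\cH e_0=0$ and $\cC z_a=z_a$. For the first, split $\eta=\eta_{\rm in}+\eta_{\rm out}$ along $\rho=\e^{1/2}$. Then
$$(\eta,\cA\eta)=(\eta_{\rm in},(1-\cC)\eta_{\rm in})+(\eta_{\rm out},\cH_\ell\eta_{\rm out})+\tO(\e^{1/2}).$$
By Lemma \ref{lQ}(iii) and the symmetry, the first term controls $\eta_{\rm in}$ modulo $z_1,z_2$. The form $\cH+C\sum g_i\otimes g_i$ controls $\eta_{\rm out}$ modulo $e_0$. By \eqref{e0}, the rank one term in $\cH_\ell$ then controls $t^2/\ell$.
\end{proof}

\section{Nonlinear estimates}

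\subsection{Decomposition of the solution}
Let $q=(q_1,q_2)=(\log D,\log L)$ and $\e=L/D$. From now on $\partial_a=\partial/\partial q_a$. Let $n_q$ be the profile of $n$ in Theorem \ref{main}, and let $\varphi_a$ be the decaying solution of $-\Delta\varphi_a=\partial_an_q$.

Consider a smooth invariant solution of mass $M_1+M_2$, with $n$ close to some $n_q$. The implicit function theorem determines $q(t)$ by the conditions
\begin{equation}\label{orth}
n=n_q+\nu,\qquad(\nu,\varphi_1)=(\nu,\varphi_2)=0 .
\end{equation}

Unless stated otherwise, we measure lengths in units of $D$. That is, we replace $\psi$ by $D\psi(D\,\cdot)$, $(n,v)$ by $D^2(n,v)(D\,\cdot)$, and $\varphi_a$ by $\varphi_a(D\,\cdot)$. Then $n_q=-R^2-V$, as in Section 3. Derivatives in $t$ and $q$ are always taken \emph{before} rescaling. A dot stands for $d/dt$, and $\partial_\tau=D^2\partial_t$. With $w=n+|\psi|^2$, the system reads
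$$i\psi_\tau=h\psi,\qquad n_\tau=-D\dv v,\qquad v_\tau=-D\nabla w .$$

The functions $\varphi_a$ are explicit. The field $\nabla\varphi_2$ equals $-(x-x_j)V$ near $x_j$, and $\nabla(\varphi_1+\varphi_2)$ is the gradient part of $xn_q$. We have $|\nabla\varphi_1|\lesssim(\e+\rho)^{-2}$, $\norm{\varphi_1}\lesssim\ell^{1/2}$ and $\norm{\varphi_2}\lesssim\e$. In such bounds $\partial_1$ costs a factor $\e^{-1}$ and $\partial_2$ costs nothing. Expanding the interactions between distinct bubbles gives
\begin{equation}\label{metric}
(\nabla\varphi_a,\nabla\varphi_b)=I_a\delta_{ab}+O(\e^2),\qquad I_1=I\e^{-2}+I',
\end{equation}
where $I=\frac12kr_0^2\int Q^4$, $I_2=k\int|Y|^2Q^4$ and $I'$ are constants. This expansion may be differentiated in $\log\e$.

Write
$$v=v_q+v_\perp,\quad v_q=D\sum_a\dot q_a\nabla\varphi_a,\qquad\psi=a_1\phi_1+a_2\phi_2+\zeta,\quad\zeta\perp\phi_1,\phi_2 ,$$
so that $\nu_\tau=-D\dv v_\perp$. Define $\eta$ as in Lemma \ref{lexp}, and set
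\begin{equation}\label{const}
\delta=\e^{1/10},\quad\sigma=\Big(\frac{2\kappa}I\Big)^{1/2}\frac{\e^2}D,\quad E=\frac{2|H|}{I_2},\quad K_*=\frac{K_1I}{\kappa I_2}.
\end{equation}
Throughout this section we assume the bootstrap bounds
\begin{gather}
\tfrac12\le\sigma(K_*\ell/E)^{1/2}\le2,\qquad|\dot q|\le1,\qquad\norm\nu\le\ell^2\e^2,\label{B1}\\
\norm{v_\perp}^2+\norm\zeta_{H^1}^2+\e^4\tn\eta^2\le D^2\delta^2,\qquad\big||a_1|^2-M_1\big|\le\e^{13/2}.\label{B2}
\end{gather}
We take $\e$ small depending on $H$. Constants in $\tO$ may depend on $H$, but those in $\lesssim$ and $O$ do not. Up to logarithms, $D$ has size $\e^2$ and $L$ has size $\e^3$. Also $\norm v\preceq\e$, and $|a_2|^2=M_2+\tO(\e^4)$ by conservation of mass.

\subsection{Adiabatic estimates}
We first show that the mass of the deepest level is almost conserved.

\begin{lemma}\label{lmass}
$\dfrac d{dt}\big(|a_1|^2+\tO(\e^7)\big)=\tO(\e^7)$.
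\end{lemma}

\begin{proof}
In this proof the unit of length is $L$, $\partial_\tau=L^2\partial_t$, and we drop the index $1$. We must show that $\partial_\tau(|a|^2+\tO(\e^7))=\tO(\e^{13})$.

Let $A=h-\lambda$ and let $G$ be its reduced inverse. Because of the spectral gap, $G$ and the semigroup $e^{-sA}$ on $\phi^\perp$ act on Sobolev spaces with polynomial weights in $\rho$, the latter with exponential decay in $s$. Each term below contains the exponentially decaying factor $\phi$. So we estimate the other factors with a weight $\langle\rho\rangle^{-N}$, without further mention.

Let $n^c$ be the part of $n_q$ formed by the small bubbles. Put
$$u=\psi-a\phi,\qquad f=\bar au=f_1+if_2,\qquad w_0=n+|a|^2\phi^2,$$
so that $w=w_0+2\phi f_1+|u|^2$. By Section 3 and \eqref{B1}-\eqref{B2},
\begin{gather*}
\norm{n-n^c}+\norm{w_0}\preceq\e^3,\qquad\norm u_{H^1}\preceq\e^2,\\
\norm{n_\tau}_{H^{-1}}+\norm{\partial_\tau w_0}_{H^{-1}}\preceq\e^5 .
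\end{gather*}
Near each centre, $u$ and $n_\tau$ are odd up to errors smaller by a factor $\tO(\e)$: their leading terms are multiples of $Z_1$ and $\partial_{Y_1}Q^2$.

We have $\phi_\tau=-G(n_\tau\phi)$. With $\mathsf r=(\psi,\phi_\tau)=\tO(\e^7)$,
$$\partial_\tau|a|^2=2(f_1,\phi_\tau),\qquad f_\tau=-iAf-|a|^2\phi_\tau+\bar{\mathsf r}u-\bar a\mathsf r\phi .$$
Consequently
$$\partial_\tau\big[|a|^2+2(f_2,G\phi_\tau)\big]=2(f_2,\partial_\tau(G\phi_\tau))+\tO(\e^{14}),$$
and the correction on the left is $\tO(\e^7)$. Moreover
$$\partial_\tau(G\phi_\tau)=-L^2G^2(\phi\Delta w)+\mathcal B(n_\tau,n_\tau),$$
where $\mathcal B:H^{-1}\times H^{-1}\to L^2$ is bounded and Lipschitz in $n$.

The terms $(f_2,\mathcal B(n_\tau,n_\tau))$ and $L^2(G^2f_2,\phi\Delta|u|^2)$ are a priori $\tO(\e^{12})$. Their leading parts pair an odd function with an even one, so they are $\tO(\e^{13})$. It remains to treat
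$$L^2\big(G^2f_2,\phi\Delta(w_0+2\phi f_1)\big)=\tO(\e^{10}).$$

At a cost $\tO(\e^{13})$, replace $A,G,\phi$ here by the same objects for $-\Delta+n^c$. Their $\tau$-derivatives are $\tO(\e^5)$, and now $\partial_\tau Gf=-if+\tO(\e^5)$ in $H^1$. Hence
$$(G^2f_2,\phi\Delta w_0)=\partial_\tau(G^3f_1,\phi\Delta w_0)+\tO(\e^7).$$
On $\phi^\perp$, let $\mathcal Kg=\phi\Delta(\phi g)$ and $\mathcal X=\int_0^\infty e^{-sA}\mathcal Ke^{-sA}ds$, so that $A\mathcal X+\mathcal XA=\mathcal K$. Direct differentiation gives
\begin{multline*}
(G^2f_2,\mathcal Kf_1)=\partial_\tau\big[\tfrac12(Gf_2,\mathcal XGf_2)-\tfrac12(Gf_1,\mathcal XGf_1)\\-(G^2f_2,\mathcal KGf_2)\big]+\tO(\e^7).
\end{multline*}
Multiplying these two identities by $L^2$ finishes the proof.
\end{proof}

We return to the unit $D$. Let $(\mu,\phi)$ be any eigenpair in Lemma \ref{lspec}(iii), with reduced resolvent $G$. We use the formulas
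\begin{equation}\label{dG}
\begin{gathered}
\phi_\tau=-G(n_\tau\phi),\\
G_\tau=-G(n_\tau-\mu_\tau)G+G^2n_\tau\,\phi\otimes\phi+\phi\otimes\phi\,n_\tau G^2 .
\end{gathered}
\end{equation}
Together with \eqref{res}, \eqref{p3} and the preceding proof, they give
\begin{equation}\label{dt}
\begin{gathered}
\norm{n_\tau}_{H^{-1}}+\norm{\phi_\tau}_{H^1}+|\mu_\tau|+\norm{G_\tau}_{H^{-1}\to L^2}+|\partial_\tau\lambda_1/\lambda_1|\preceq\e^3,\\
\norm{\phi_2n_\tau}_{H^{-1}}\preceq\e^4,\qquad\norm{\partial_\tau\phi_1}_{H^j}\preceq\e^{3-j}\quad(j=-1,0,1),\\
\partial_\tau a_j=-i\lambda_ja_j+\tO(\e^3),\qquad\zeta_\tau=-ih\zeta+\tO_{H^{-1}}(\e^3).
\end{gathered}
\end{equation}
The gain in $\phi_2n_\tau$ comes from $|\phi_2|\preceq\e+\rho$ and $\norm{\nu_\tau}_{H^{-1}}\preceq\e^4$. We also have
\begin{equation}\label{w}
\begin{gathered}
w=2\re(\bar a_1a_2)\phi_1\phi_2+\tilde w,\qquad\norm{\phi_1\phi_2}\preceq\e,\\
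\tilde w=w_{\rm ad}+2\re(\bar a_1\phi_1+\bar a_2\phi_2)\zeta+\tO_{L^2}(\e^4),\qquad\norm{\tilde w}\lesssim D\delta .
\end{gathered}
\end{equation}
The last bound uses \eqref{wad} and Lemmas \ref{lspec}(ii) and \ref{lcoer}.

The intermediate levels are negative directions of the energy, so they need a separate estimate.

\begin{lemma}\label{lb}
Let $(\mu,\phi)$ be an intermediate eigenpair and $b=(\psi,\phi)$. There is $\tilde b=b+\tO(\e^3)$ such that $\big|\frac d{dt}|\tilde b|\big|\lesssim\ell^{-1/2}D\delta$.
\end{lemma}

\begin{proof}
Call a term \emph{removable} if it equals $(\partial_\tau+i\mu)\tO(\e^3)+O(\ell^{-1/2}D^3\delta)$. In particular $\tO(\e^7)$ is removable. It suffices to show that $(\partial_\tau+i\mu)b=icb$ modulo removable terms, with $c=O(D^2)$ real.

We have $(\psi,G\phi_\tau)\preceq\e^3$ and
$$(\partial_\tau+i\mu)\big[b-i(\psi,G\phi_\tau)\big]=-i(\psi,\partial_\tau(G\phi_\tau)).$$
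For $j\ge1$,
$$G^j\psi=a_2(\lambda_2-\mu)^{-j}\phi_2+O(\e^{2j})\phi_1+G^j\zeta,\qquad\text{so}\quad\norm{n_\tau G^j\psi}_{H^{-1}}\preceq\e^4 .$$
By \eqref{dG}, each term quadratic in $n_\tau$ contains either such a factor or $b$. These terms are therefore $\tO(\e^7)$. We are left with
$$iD^2\big(\Delta(\phi G^2\psi),w\big).$$
From $\norm{uu'}_{H^2}\lesssim\norm u_{H^2}\norm{u'}_{L^\infty}+\norm u_{L^\infty}\norm{u'}_{H^2}$ we get
$$\Delta(\phi G^2\psi)=a_2(\lambda_2-\mu)^{-2}\Delta(\phi\phi_2)+\tO_{L^2}(\e).$$
Let $F=M_2^{-1/2}\Delta(\phi^0R)$. We expand
$$\Delta(\phi\phi_2)=2\nabla\phi\cdot\nabla\phi_2+(2n-\mu-\lambda_2)\phi\phi_2 .$$
Lemma \ref{lspec}(iii) and \eqref{p3}, with $\norm{\nabla\phi}_{L^4}\norm{\nabla\phi_{**}}_{L^4}\preceq\e$, show that $\norm{\Delta(\phi\phi_2)-F}\lesssim\ell^{-1/2}$. Similarly $\norm{\Delta(\phi G\psi)}\preceq1$.

Consider the first term of $w$ in \eqref{w}. The coefficient $c_1=(\Delta(\phi G^2\psi),\phi_1\phi_2)$ satisfies $|c_1|+|\partial_\tau c_1|\preceq\e$. Indeed, the derivative of $\psi$ replaces $G^2\psi$ by $-i(G+\mu G^2)\psi$, and the other derivatives are estimated by \eqref{dt} after moving one gradient onto $\phi_1\phi_2$. Since $\bar a_1a_2$ oscillates with frequency of order $\e^{-2}$, one integration by parts shows that this contribution is removable.

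By \eqref{w}, what remains is, modulo removable terms, a real multiple of
$$iD^2a_2\big[(w_{\rm ad},F)+2\re\bar a_2(\zeta,F_1)\big],\qquad F_1=M_2^{-1/2}RF .$$
We have $(w_{\rm ad},F)\preceq\e^2$, and its $\tau$-derivative is $\tO(\e^3)$. Since $a_2$ oscillates with frequency $\lambda_2\ne\mu$, the first term is removable. The second is $iD^2$ times
$$|a_2|^2(\zeta,F_1)+a_2^2(\bar\zeta,F_1).$$

The function $F_1$ is radial. Write $F_1=c_2\phi^0+(h_0-\mu^0)g$. Also put $\mu'=-2-\mu^0>-1$. We claim that there is a radial $g'$, uniformly bounded in $C^1$, with
$$\norm{g'}_{H^1}\lesssim\ell^{1/2},\qquad\norm{(h_0-\mu')g'-F_1}\lesssim\ell^{-1/2}.$$
If $\mu'<0$, it is not an eigenvalue, by Lemma \ref{lR}(ii). If $\mu'>0$, we truncate at $r=\ell$ a radial solution, which is $O(r^{-1/2})$. If $\mu'=0$, Lemma \ref{lR}(ii) provides a bounded radial solution, which we truncate at $r=\ell^{1/2}$. This proves the claim.

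With the cut-off $\chi_\e$ of Lemma \ref{lspec}, we obtain in $H^{-1}$
\begin{align*}
(h-\mu)\chi_\e g&=F_1-c_2\phi+O(\ell^{-1/2}),\\
(h-2\lambda_2+\mu)\chi_\e g'&=F_1+O(\ell^{-1/2}).
\end{align*}
By \eqref{dt} and $\norm\zeta_{H^1}\le D\delta$, it follows that, up to $O(\ell^{-1/2}D\delta)$,
\begin{align*}
(\partial_\tau+i\mu)(\zeta,\chi_\e g)&=-i(\zeta,F_1)+ic_2b,\\
(\partial_\tau+i\mu)\big[a_2^2(\bar\zeta,\chi_\e g')\big]&=ia_2^2(\bar\zeta,F_1).
\end{align*}
Thus only a real multiple of $iD^2b$ survives.
\end{proof}

\begin{lemma}\label{lav}
(i) Let $F(t)$ be real, with $\norm F_{H^{-1}}\preceq\e^j$ for some $0\le j\le1$ and $\norm{F_\tau}_{H^{-1}}\preceq\e^3$. Then
$$\re\bar a_2(\zeta,F)=\partial_\tau\tO(\e^2)+\tO(\e^{4+j}).$$

(ii) For a fixed admissible $f$,
\begin{equation}\label{avg}
\frac d{dt}\Big[\frac{(v,\nabla\Delta^{-1}f)}D+\tO(\e^2)\Big]=\frac{\e^2}{D^2}(\cH_\ell\eta,f)+\tO(\e^{-3/2}).
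\end{equation}
\end{lemma}

\begin{proof}
(i) Let $g\perp\phi_1,\phi_2$ solve $(h-\lambda_2)g=F$ modulo $\phi_1,\phi_2$. By \eqref{res} and \eqref{dt}, $\norm g_{H^1}\preceq\e^j$ and $\norm{g_\tau}\preceq\e^3$. Since $(\psi,g)=(\zeta,g)$,
$$\partial_\tau[\bar a_2(\zeta,g)]=-i\bar a_2(\zeta,F)-\bar a_2\sum_la_l(\partial_\tau\phi_l,g)+\tO(\e^5).$$
Take imaginary parts. The term $l=2$ is real, and the term $l=1$ is $\tO(\e^{4+j})$.

(ii) The derivative of $D^{-1}(v,\nabla\Delta^{-1}f)$ is $D^{-2}(w,f)+\tO(\e^{-1})$. Insert \eqref{w} and \eqref{wad}. We have $(\phi_1\phi_2,f)\preceq\e^{5/2}$, by parity and admissibility. The terms $(\phi_1\zeta,f)$ and $\e^2(\cC\eta,f)$ are $\tO(\e^3)$. In the last term we replace $\sqrt{M_2}\phi_2$ by $R$ and apply (i).
\end{proof}

\subsection{Energy and virial estimates}
Let $\mathbf p=\im\bar\psi\nabla\psi$. For a vector field $X$, let $J_X$ be $\int X\cdot(\mathbf p+nv)$ in the original variables. In our units,
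$$J_X=\int X\cdot(\mathbf p+D^{-1}nv).$$
The local conservation of momentum \cite{Mv} reads $D^2\dot J_X=\mathcal V_X+\mathcal T_X$, where
\begin{gather*}
\mathcal V_X=(B_X\psi,\bar\psi)+\tfrac12\int n^2\dv X,\\
B_X=-2\dv(\nabla X\,\nabla)+n\dv X-\tfrac12\Delta\dv X,\\
\mathcal T_X=\int\nabla X:\big(v\otimes v-\tfrac12|v|^2\mathrm{Id}\big)+X_\tau\cdot(\mathbf p+D^{-1}nv).
\end{gather*}

Let $\chi$ be a smooth cut-off, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\chi_D=\chi\Big(\frac{2\log|x|}\ell\Big),\qquad\chi_L=\chi\Big(\frac{\log\log(\rho/\e)}{\log(\ell/4)}\Big),$$
with $\chi_L=1$ for $\rho\le\e$. Define $X_D=\chi_D^2x$, and $X_L=\chi_L^2(x-x_j)$ near $x_j$. These fields are supported in $|x|\le\e^{-1/2}$ and $\rho\le\e^{3/4}$ respectively. Let $J_D,J_L$ be the corresponding functionals, and set
\begin{gather*}
\pi_1=J_D-J_L,\qquad\pi_2=J_L,\qquad\omega_a=\pi_a/I_a,\\
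\sH(q,\pi)=\frac{\pi_1^2}{2I_1}+\frac{\pi_2^2}{2I_2}+U,\qquad U=\frac{-\kappa\e^2+K\e^4}{D^2}.
\end{gather*}

Differentiating \eqref{orth} gives $D^{-1}(v_\perp,\nabla\varphi_a)\preceq\e$. By \eqref{p3}, $\norm{\mathbf p}_{L^1}\preceq\e$. The formulas for $\nabla\varphi_a$ then give $\pi_a=D^{-1}(v,\nabla\varphi_a)+\tO(\e^{1/2})$. With \eqref{metric} we obtain
\begin{equation}\label{mod}
\dot q_1=\omega_1+\tO(\e^{5/2}),\qquad\dot q_2=\omega_2+\tO(\e^{1/2}).
\end{equation}

By conservation of mass,
$$(h\psi,\bar\psi)=M_1\lambda_1+M_2\lambda_2+((h-\lambda_2)\zeta,\bar\zeta)+(\lambda_1-\lambda_2)(|a_1|^2-M_1).$$
So \eqref{U}, \eqref{B2} and \eqref{mod} yield
\begin{gather}
H=\sH(q,\pi)+\mathcal E+\tO(\e^{1/2}),\label{en}\\
D^2\mathcal E=\tfrac12\norm{v_\perp}^2+\mathcal P(\eta,\zeta),\qquad\mathcal P(\eta,\zeta)=\tfrac12\e^4(\eta,\cA\eta)+((h-\lambda_2)\zeta,\bar\zeta).\notag
\end{gather}
The negative directions are measured by
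$$\mathfrak b^2=\sum|b|^2+\e^4\sum_i(\eta,g_i)^2,$$
where the first sum runs over the intermediate levels. Lemmas \ref{lspec} and \ref{lcoer} give $\mathcal E\preceq\delta$ and
\begin{equation}\label{coer}
\norm{v_\perp}^2+\norm\zeta_{H^1}^2+\e^4\tn\eta^2\lesssim D^2\mathcal E+C\mathfrak b^2+\tO(\e^{9/2}).
\end{equation}

\begin{lemma}\label{lvir}
We have $\dot\omega_1\preceq1$ and $\dot\omega_2\preceq\e^{-2}$. Moreover
$$\dot J_D=2U+\mathcal S_D,\qquad\frac d{dt}\big(J_L+\tO(\e)\big)=-\partial_2\sH+\mathcal S_L ,$$
where $\mathcal S_D$ and $\mathcal S_L$ are $\tO(\delta)$, and both are bounded below by $-C\mathfrak b^2/D^2-o(\delta^2)$.
\end{lemma}

\begin{proof}
\emph{The field $X_D$.} Here $\nabla X_D=\chi_D^2\mathrm{Id}+O(1/\ell)$. Where $\chi_D\ne1$, we have $\psi=\zeta$ and $n=\e^2\eta$ up to $O(\e^\infty)$, and $v_q$ has norm $O(D\e^{1/4})$. The tensor in $\mathcal T_X$ is trace free. The terms containing $\Delta\dv X_D$ and $\partial_\tau X_D$ are $\tO(\e^{9/2})$. Hence, by \eqref{U} and Lemma \ref{lcoer},
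$$D^2\mathcal S_D=2\mathcal P(\eta,\zeta)-\int(1-\chi_D^2)(2|\nabla\zeta|^2+\e^4\eta^2)+o(D^2\delta^2).$$
The right side is at least $2\mathcal P(\chi_D\eta,\chi_D\zeta)-o(D^2\delta^2)$. The cut-off changes the projections on the eigenfunctions and on the $g_i$ by $O(\e^\infty)$. So the lower bound follows from Lemmas \ref{lspec} and \ref{lcoer}.

\emph{The field $X=X_L$: potential part.} We have $\nabla X=\chi_L^2\mathrm{Id}+O(\ell^{-1/2})$. Where $\chi_L\ne1$, both $\phi_1$ and $V$ are $O(\e^\infty)$. Hence $B_X\phi_1=2\lambda_1\phi_1$, and the cross terms containing $\phi_1$ vanish. Four terms remain.

(a) On the support of $X$, $R^2+\e^2\nu_\ell$ has norm $\tO(\e^{9/4})$. By \eqref{l1} and Lemma \ref{lcoer},
$$2|a_1|^2\lambda_1+\tfrac12\int n^2\dv X=\e^4\big(\chi_L\eta,(1-\cC)\chi_L\eta\big)+o(D^2\delta^2).$$
The main term is nonnegative by Lemma \ref{lQ}(iii).

(b) We have
$$|\nabla\chi_L|^2+|\Delta\dv X|\lesssim\frac1{\log\ell}\,\frac1{\rho^2\log^2(\rho/\e)} .$$
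By Hardy's inequality and Lemma \ref{lspec}(ii), the integral of $|\zeta|^2$ against this weight is $o(\norm\zeta_{H^1}^2)$. So
$$(B_X\zeta,\bar\zeta)=2\int|\nabla(\chi_L\zeta)|^2-V|\chi_L\zeta|^2+o(D^2\delta^2).$$
By Lemma \ref{lQ}(ii) and $\zeta\perp\phi_1$, this is at least $-o(D^2\delta^2)$.

(c) By \eqref{p3} and \eqref{dt}, $F=B_X\phi_2$ satisfies the hypotheses of Lemma \ref{lav}(i) with $j=3/4$. Thus the cross term is
$$2\re\bar a_2(\zeta,F)=\partial_\tau\tO(\e^2)+\tO(\e^{19/4}).$$

(d) The eigenvalue equation gives $(B_X\phi_2,\phi_2)=\int\phi_2^2\dv(Xn)$. After an integration by parts, $\nu-R^2$ contributes $\tO(\e^{17/4})$. Since $\dv(XV)=-\e\partial_\e V$, the rest is $-\e\partial_\e\lambda_2$ at fixed $\nu$. By Lemmas \ref{lexp} and \ref{lcoer},
$$|a_2|^2(B_X\phi_2,\phi_2)=-D^2\partial_2U+\e^4(\cH_\ell\eta,2\nu_\ell-\nu^{(1)})+o(D^2\delta^2).$$
By \eqref{avg}, the middle term equals $\partial_\tau\tO(\e)+\tO(\e^{9/2})$.

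\emph{The field $X=X_L$: kinetic part.} For a gradient field $v$, the first term of $\mathcal T_X$ equals $-\int(X\cdot v)\dv v$. Its part quadratic in $v_\perp$ is $O(\ell^{-1/2}D^2\delta^2)$. For the rest we use $-D\dv v_q=\partial_\tau n_q$, $-XV=\nabla\varphi_2$ and $\partial_a\varphi_2=\partial_2\varphi_a$. The terms containing $\mathbf p$, $\nu$ or $R^2$ are $\tO(\e^5)$. With \eqref{metric} and \eqref{mod}, we find
$$D^{-2}\mathcal T_X=\tfrac12\omega_1^2\partial_2I_1+\sum_a\omega_aD^{-1}(v_\perp,\nabla\Theta_a)+o(\delta^2),$$
where $\Theta_a=\partial_2\varphi_a+X\cdot\nabla\varphi_a$. These functions satisfy
$$\norm{\Theta_1}+\norm{\nabla\Theta_2}\preceq1,\qquad\norm{\Theta_2}\preceq\e,\qquad\norm{\nabla\Theta_1}+\norm{\dot\Theta_a}\preceq\e^{-1}.$$

Before any integration by parts in time, every contribution to $\dot J_D$ and $\dot J_L$ listed above is $\tO(\e^{-2})$. This gives the bounds on $\dot\omega_a$. Since $\dot\nu=-D^{-1}\dv v_\perp$, it follows that
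$$\omega_aD^{-1}(v_\perp,\nabla\Theta_a)=\frac d{dt}\big[\omega_a(\nu,\Theta_a)\big]+\tO(\e),$$
and the bracket is $\tO(\e^2)$. Finally $\frac12\omega_1^2\partial_2I_1-\partial_2U=-\partial_2\sH$. The bound $\tO(\delta)$ for the remainders follows from Lemma \ref{lcoer}.
\end{proof}

It remains to describe the unstable modes. Let $A_i=\e^2D^{-1}(\eta,g_i)$.

\begin{lemma}\label{lhyp}
There are continuous functions of the state
$$W_i^\pm=A_i\pm(\vartheta_iD)^{-1}(v_\perp,\nabla g_i)+\tO(\e^{1/2})$$
such that $D\dot W_i^\pm=\pm\vartheta_iW_i^\pm+O(\ell^{-1/2}\delta)$.
\end{lemma}

\begin{proof}
The equation for $\nu$ gives $\dot A_i=D^{-2}(v_\perp,\nabla g_i)+\tO(1)$. Apply \eqref{avg} to $f=\vartheta_i^2e_i=\Delta g_i$. By Lemma \ref{lcoer},
$$\e^2(\cH_\ell\eta,e_i)=DA_i+O(\ell^{-1/2}D\delta).$$
The contribution of $v_q$ is
$$D^{-1}(v_q,\nabla g_i)=\sum_a\omega_a(\partial_an_q,g_i)+\tO(\e^{1/2}).$$
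The coefficients here are $O(1)$ for $a=1$ and $O(\e^2)$ for $a=2$. By Lemma \ref{lvir}, the time derivative of the sum is $\tO(1)$. We subtract this sum from the bracket in \eqref{avg} and combine the two equations.
\end{proof}

\section{Construction of a solution blowing up in infinite time}

From now on the correction of Lemma \ref{lvir} is included in $\pi_2$, and $\pi_1=J_D-\pi_2$. This does not affect \eqref{mod} or \eqref{en}. Since $(\partial_1+\partial_2)\sH=-2U$,
\begin{equation}\label{pi}
\dot\pi_1=-\partial_1\sH+\mathcal S_D-\mathcal S_L,\qquad\dot\pi_2=-\partial_2\sH+\mathcal S_L .
\end{equation}

\subsection{The reduced equation}
By \eqref{en}, $\sH=H+\tO(\delta)$. This forces $\omega_1^2=\sigma^2+\tO(\e^2)$. We choose the branch $\omega_1=-\sigma+\tO(\e^2)$, which persists by continuity. A direct computation gives
\begin{equation}\label{d2H}
\partial_2\sH=2\sH-I'\omega_1^2-I_2\omega_2^2+(2K-K_1)\e^4/D^2 .
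\end{equation}
Hence, for a constant $c'$,
$$\dot\omega_2=E+\omega_2^2-(K_*\ell+c')\sigma^2+\tO(\delta).$$
Put $y=\sigma^{-1/2}$ and $P=-y(\omega_2+\frac32\sigma)$, and define $m$ by
$$K_*(m+\log y)=K_*\ell+c'-\tfrac94 .$$
Then $m+\frac12\log D$ is a constant. Up to errors $\tO(\delta)$,
\begin{equation}\label{ode}
\dot y=P,\qquad\dot P=-Ey+K_*(m+\log y)y^{-3},\qquad\dot m=\tfrac12y^{-2}.
\end{equation}

Let $y_*(m)\sim(K_*m/E)^{1/4}$ be the large root of $Ey^4=K_*(m+\log y)$. Put $\xi=y-y_*$ and $P_*=P-\frac12y_*'y_*^{-2}$. Write the second equation in \eqref{ode} as $\dot P=-\mathsf F(\xi,m)$, and let
$$\mathcal L=\tfrac12P_*^2+\int_0^\xi\mathsf F(\xi',m)d\xi' .$$
In this paragraph constants may depend on $H$. We have $\partial_\xi\mathsf F(0,m)=4E-K_*y_*^{-4}$. So, for bounded $\xi$,
\begin{gather*}
\mathsf F=(4E+o(1))\xi,\qquad\partial_m\mathsf F=O(m^{-2}|\xi|+m^{-5/4}\xi^2),\\
\dot\xi=P_*+\tfrac12y_*'(y_*^{-2}-y^{-2})+\tO(\delta),\qquad\dot P_*=-\mathsf F+O(m^{-11/4}).
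\end{gather*}
The product $y_*'(y_*^{-2}-y^{-2})\mathsf F$ is nonnegative. As long as $\mathcal L\le m^{-2}$, we therefore have $\dot{\mathcal L}\ge-Cm^{-15/4}$, that is, $d\mathcal L/dm\ge-Cm^{-13/4}$. If $\xi=0$ and $P_*=\tO(\delta)$ at some time, then $\mathcal L\le Cm^{-9/4}$ at all earlier times at which \eqref{B1}-\eqref{B2} hold, provided $m$ is large. At those times
\begin{equation}\label{rates}
\sigma\sim\Big(\frac E{K_*\ell}\Big)^{1/2},\qquad\omega_1\sim\dot q_1\sim-\sigma,\qquad\omega_2\sim\dot q_2\sim-\tfrac32\sigma .
\end{equation}

\subsection{Uniform backward estimates}
Fix $|H|$ large, and then $m_0$ large depending on $H$. For an integer $N>m_0$ we prescribe data at a time $t_N$. Let $q$ be determined by $m=N$ and $y=y_*(N)$. For a vector $\alpha$ with $|\alpha|\le\frac32\ell^{-1/4}\delta$, take
\begin{gather*}
\nu=\e^2(\nu_\ell+t_1z_1+t_2z_2)-D\sum_i\alpha_ie_i,\\
\psi=\sqrt{M_1}\phi_1+\sqrt{M_2}\phi_2,\qquad v=D(s_1\nabla\varphi_1+s_2\nabla\varphi_2).
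\end{gather*}
Here $\nu_\ell$ and the $e_i$ are replaced by smooth approximations, within $\e^{10}$ in $L^2$, and $t_1,t_2$ are fixed by \eqref{orth}. The number $s_2$ is the value of $\omega_2$ for which $P_*=0$. The number $s_1<0$ is chosen so that the Hamiltonian equals $H$.

The matrix $(z_a,\varphi_b)$ is asymptotically diagonal, with diagonal entries comparable to $1$ and $\e$. Since $\norm{\nu_\ell}\lesssim\ell$, $\norm{\varphi_1}\lesssim\ell^{1/2}$ and $\norm{\varphi_2}\lesssim\e$, conditions \eqref{orth} and \eqref{B2} imply, at any time,
\begin{equation}\label{nu}
\norm\nu\lesssim\ell^{3/2}\e^2 .
\end{equation}
At $t_N$ we have $\zeta=0$, $|a_1|^2=M_1$, $\norm{v_\perp}\preceq D\e$ and $W^\pm=\alpha+\tO(\e^{1/2})$. So \eqref{B1}-\eqref{B2} hold strictly, and $\mathcal E(t_N)=o(\delta^2)$.

Solve backward as long as $m\ge m_0$, the bounds \eqref{B1}-\eqref{B2} hold, and $|W^-|<\ell^{-1/4}\delta$. We show that \eqref{B1}-\eqref{B2} are strictly improved.

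For \eqref{B1} this follows from \eqref{rates} and \eqref{nu}. By \eqref{rates}, $\int_t^{t_N}\sigma f\,dt'\le Cf(t)$ whenever $f$ is a fixed positive power of $\e$, or $f=D\delta$. Thus Lemma \ref{lmass} gives $|a_1|^2-M_1\preceq\e^7$. Since $\ell^{-1/2}\lesssim\sigma E^{-1/2}$, Lemma \ref{lb} gives $|b|\lesssim E^{-1/2}D\delta$. By Lemma \ref{lhyp}, $W^+$ is damped backward in time, so $|W^+|\le2\ell^{-1/4}\delta$. Altogether
$$\mathfrak b^2\lesssim(E^{-1}+\ell^{-1/2})D^2\delta^2 .$$

By \eqref{pi},
$$\frac d{dt}\sH=\omega_1\mathcal S_D+(\omega_2-\omega_1)\mathcal S_L+\sum_a(\dot q_a-\omega_a)\partial_a\sH .$$
We have $\partial_1\sH\preceq\e^{-2}$, and $\partial_2\sH\preceq1$ by \eqref{d2H}. So the sum is $\tO(\e^{1/2})$, by \eqref{mod}. By \eqref{rates}, both $\omega_1$ and $\omega_2-\omega_1$ are negative and comparable to $\sigma$. The lower bounds of Lemma \ref{lvir} therefore give
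$$\frac d{dt}(H-\sH)\ge-(CE^{-1}+o(1))\sigma\delta^2 .$$
Integrating from $t$ to $t_N$ and using \eqref{en}, we get $\mathcal E\le(CE^{-1}+o(1))\delta^2$, with $C$ independent of $H$. By \eqref{coer}, this improves \eqref{B2} when $|H|$ and $m_0$ are large.

The backward evolution can thus stop before $m=m_0$ only because $|W^-|\ge\ell^{-1/4}\delta$. By Lemma \ref{lhyp}, the quantity $|W^-|\ell^{1/4}/\delta$ is strictly decreasing in $t$ whenever it equals $1$. Suppose that every $\alpha$ leads to such an exit. Then the exit time is continuous in $\alpha$, and it equals $t_N$ on the boundary of the ball. The value of $W^-/|W^-|$ at the exit time defines a continuous map from the ball to the sphere. On the boundary this map is homotopic to $\alpha/|\alpha|$. This contradicts Brouwer's theorem.

Hence, for each $N$, some $\alpha$ gives a solution $(\psi_N,n_N,v_N)$ satisfying all the estimates for $m_0\le m\le N$. We translate time so that $m=m_0$ at $t=0$. By \eqref{ode} and \eqref{rates}, $t_N\to\infty$ and, uniformly in $N$,
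\begin{equation}\label{m}
m(t)\sim\Big(\frac{9E}{16K_*}\Big)^{1/3}t^{2/3},\qquad\log\frac1D\sim2m,\qquad\log\frac1L\sim3m .
\end{equation}

\subsection{Passage to the limit}
We return to the original variables. The solutions are bounded in the energy space on compact time intervals. By \eqref{B2} and the decay of the eigenfunctions, $\norm{\nabla\psi_N}_{L^2(|x|>1)}\lesssim\delta(t)$, which is integrable in time. Moreover
$$\Big|\frac d{dt}\norm{(|x|-1)_+\psi_N}\Big|\le2\norm{\nabla\psi_N}_{L^2(|x|>1)},$$
and the weighted norm is bounded at $t_N$. So $\norm{x\psi_N(t)}$ is bounded uniformly in $N$ and $t$.

Along a subsequence, $q_N\to q$ locally uniformly. For every $t$, the solutions converge weakly in the energy space, and $\psi_N$ converges strongly in $L^2\cap L^4$. The limit $(\psi,n,v)$ solves \eqref{z1}-\eqref{z2} on $[0,\infty)$. On short intervals it inherits the bounds in the Bourgain spaces of the local theory. It is therefore the continuous energy solution with its initial data. The asymptotics in Theorem \ref{main} follow from \eqref{B1}-\eqref{B2}, Section 3 and \eqref{m}, by weak lower semicontinuity.

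It remains to identify the Hamiltonian $H_\infty$ of the limit. For every $t$,
$$H-H_\infty=\lim_N\ \norm{\nabla(\psi_N-\psi)}^2+\tfrac12\norm{n_N-n}^2+\tfrac12\norm{v_N-v}^2 .$$
For fixed $t$, the eigenfunctions $\phi_1,\phi_2$ are bounded in $H^2$ and decay uniformly. So, by \eqref{B2}, the sequence lies within $C\delta(t)$ of a compact subset of the energy space. Hence $|H-H_\infty|\lesssim\delta(t)^2$. Letting $t\to\infty$ gives $H_\infty=H$, and Theorem \ref{main} is proved. \qed

\end{document}
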